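# Global weak solutions of the three-dimensional compressible Navier–Stokes equations for γ > 7/6

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the three-dimensional isentropic Navier–Stokes equations with constant viscosities have global weak solutions for all finite-energy data and every adiabatic exponent γ > 7/6. The result holds on the torus and in bounded domains with the no-slip condition. The previous thresholds were 4/3 and 3/2 respectively. The main step shows that Serre's estimate ρ ∈ L^{γ+1/3} for inviscid gases survives viscosity, up to an arbitrarily small loss of derivatives.

## 1. Introduction

Let Ω be $\mathbb T^3$, or a bounded smooth domain in $\mathbb R^3$ with $u|_{\partial\Omega}=0$. We consider

$$
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad 
\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla P=\mu\Delta u+(\mu+\lambda)\nabla\operatorname{div}u, \tag{1}
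$$

with $P=\rho^\gamma$ and constants $\mu>0$, $2\mu+3\lambda\ge0$. Put $\nu=2\mu+\lambda$. The data $(\rho,\rho u)|_{t=0}=(\rho_0,m_0)$ satisfy

$$
0\le\rho_0\not\equiv0,\qquad m_0=0\text{ on }\{\rho_0=0\},\qquad 
E_0:=\int_\Omega\Big(\frac{|m_0|^2}{2\rho_0}+\frac{\rho_0^\gamma}{\gamma-1}\Big)<\infty. \tag{2}
$$

A *global finite-energy renormalized weak solution* is a pair $(\rho,u)$ with the following properties for every $T>0$.

* We have $0\le\rho\in C_w([0,T];L^\gamma)$, $\rho u\in C_w([0,T];L^{2\gamma/(\gamma+1)})$ and $u\in L^2(0,T;H^1_0)$, with $H^1$ in place of $H^1_0$ on the torus. The data are attained.
* The equations (1) hold in distributions.
* For $b(z)=z$, and for all $b\in C^1[0,\infty)$ that are constant near infinity,
$$
\partial_tb(\rho)+\operatorname{div}(b(\rho)u)+(\rho b'(\rho)-b(\rho))\operatorname{div}u=0. \tag{3}
$$
For a bounded domain, (3) holds on $\mathbb R^3$ after extending $\rho,u$ by zero.
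* For almost every $t$,
$$
\int_\Omega\Big(\frac{\rho|u|^2}2+\frac{\rho^\gamma}{\gamma-1}\Big)(t)+\int_0^t\!\!\int_\Omega\big(\mu|\nabla u|^2+(\mu+\lambda)(\operatorname{div}u)^2\big)\le E_0. \tag{4}
$$

### Previous results

Lions [15] proved existence for $\gamma\ge9/5$, and Feireisl, Novotný and Petzeltová [6] for $\gamma>3/2$. For $\gamma\le3/2$ the energy bounds do not prevent concentration of $\rho u\otimes u$; see Hu [9]. The full range $\gamma>1$ is known for spherically symmetric flows [11] and for steady flows [17].

The best result I know for general data is the recent theorem of Hong, Peng and Zhu [8], which gives existence on $\mathbb T^3$ for $\gamma>4/3$. For the no-slip problem I know of no improvement on $\gamma>3/2$. Liu and Zhang [16] study the whole-space problem through fractional momentum bounds. I have not been able to check their range of exponents, and $\mathbb R^3$ is not treated here.

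### New results

**Theorem 1.** *Let $\gamma>7/6$. For all data satisfying (2), system (1) has a global finite-energy renormalized weak solution. This holds on $\mathbb T^3$, and in every bounded smooth domain with the no-slip condition.*

This covers $\gamma=1+2/f$ for gases with $f\le11$ degrees of freedom, including $\gamma=4/3,\ 9/7,\ 5/4,\ 6/5$. The range $1<\gamma\le7/6$ is not settled here.

The theorem rests on a local estimate. Let $\rho^r(t,x)$ be the average of $\rho$ over $(t-r,t+r)\times B(x,r)$.

**Theorem 2.** *Let $\gamma\geq1$. Suppose $(\rho,u,P)$ solves (1) in distributions on $(0,T)\times\Omega$, with $\rho\ge0$, $P\ge\rho^\gamma$ and*
$$
\operatorname*{ess\,sup}_t\int_\Omega(\rho+\rho|u|^2+P)+\|u\|_{L^2H^1}^2\le E.
$$
*For every compact $\mathcal K\subset(0,T)\times\Omega$, every $\varepsilon>0$ and all $r\le r_0(\mathcal K)$,*
$$
\iint_{\mathcal K}(\rho^r)^{\gamma+1/3}\le C(\mathcal K,E,\gamma,\nu,\varepsilon)\,r^{-\varepsilon}.
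$$

The threshold in Theorem 1 is the condition $\gamma+1/3>3/2$.

### Origin of the method

The starting point is the density estimate in Mei's paper on two-dimensional MHD [14, (3.6)–(3.15)], which follows Vaigant–Kazhikhov [19] and Huang–Li [10]. One takes the divergence of the momentum equation, so that viscosity enters only through the scalar effective flux. Potentials and the Coifman–Meyer commutator estimate then give control of $\rho$ beyond the energy bound.

We use this idea twice. In Sections 3–5 we replace the Newtonian potential by convex potentials, which give the inertial terms a sign. In Section 6 we use the Newtonian potential and the commutator in their original form.

The use of optimal transport potentials on the mass–momentum tensor is due to Serre [18], who obtained $\rho^{1/3}P\in L^1$ for the Euler equations. His proof does not apply directly to (1), because the Hessian of a convex function is only a measure and cannot be paired with $\operatorname{div}u\in L^2$.

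We resolve this by an induction over ellipsoids. On each ellipsoid, either a smoothed transport potential makes the viscous term harmless, or the pressure allows a subdivision into ellipsoids of a better shape. Losing a fixed constant per large change of scale is a device familiar from multilinear Kakeya estimates [7]. The smoothing is the logarithmic Laplace transform, as in [2]. The passage from Morrey-type bounds to kinetic energy bounds comes from the steady theory; see [17].

## 2. Quoted results

**(Q1) Brenier's theorem [1].** Let $\omega$ be an absolutely continuous probability measure on the unit ball $B_1\subset\mathbb R^4$. There is a convex $\psi$ whose gradient pushes $\omega$ forward to normalized Lebesgue measure on $B_1$.

**(Q2) Log-concave densities [12].** There are absolute constants $C_1,c_1>0$ such that every log-concave probability density $h$ on $\mathbb R^4$ with mean zero and identity covariance satisfies $h(\zeta)\le C_1e^{-c_1|\zeta|}$.

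**(Q3) Commutator estimate [3]; compare [14, Lemma 2.7].** Let $\mathcal R=\partial_i\partial_j\Delta^{-1}$ on $\mathbb R^3$, $2<q<\infty$ and $1/s=1/2+1/q$. Then
$$
\|a\,\mathcal R\sigma-\mathcal R(a\sigma)\|_{W^{1,s}}\le C\|a\|_{H^1}\|\sigma\|_{L^q}.
$$

**(Q4) DiPerna–Lions theory [4], [13].** Let $u\in L^2H^1$, let $\sigma$ be bounded with compact support, and let $\eta_\ell$ be a spatial mollifier. Then
$$
\operatorname{div}(u(\sigma*\eta_\ell))-\operatorname{div}(u\sigma)*\eta_\ell\to0\quad\text{in }L^2L^s,\qquad 1\le s<2.
$$
Moreover, $L^2$ solutions of $\partial_t\sigma+\operatorname{div}(\sigma u)=S\in L^1$ satisfy (3) with right side $b'(\sigma)S$.

**(Q5) Existence with artificial pressure [5], [6], [15].** For $1<\gamma<5$ and $\delta>0$, system (1) with $P=\rho^\gamma+\delta\rho^5$ has a finite-energy renormalized weak solution on any finite time interval, for any finite-energy data. The energy in (4) then includes $\delta\rho^5/4$.

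## 3. A smoothed transport potential

In Sections 3 and 4, $B_a$ is the ball of radius $a$ about the origin in $\mathbb R^4$. The constants $C,c$ are absolute unless a dependence is shown. In particular, they do not depend on the parameter $K$.

A positive definite matrix $N$ is *adapted* to an ellipsoid $\mathcal E$ if $\mathcal E=\{z:|N^{1/2}(z-z_0)|<d\}$ for some $z_0$ and $d$. It is unique up to a positive factor. We write $a\mathcal E$ for the concentric dilate.

**Lemma 3.** *Let $K\ge2$, and let $\omega$ be an absolutely continuous probability measure on $B_1$. There are a smooth function $\Psi$, finitely many ellipsoids $F_i$ covering $B_1$, and matrices $H_i$ adapted to $F_i$, such that:*

1. *$|\Psi|+|\nabla\Psi|\le C$ and $I\le\nabla^2\Psi\le2KI$ on $B_2$;*
2. *$2F_i\subset B_{3/2}$, $\sum_i1_{2F_i}\le C$ and $|F_i|\le|B_1|/K$;*
3. *$H_i\le2\nabla^2\Psi$ on $2F_i$;*
4. *$\omega(F_i)\le C|F_i|\det H_i$.*

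*Proof.* Take $\psi$ from (Q1) and set $V(\xi)=\sup_{y\in B_1}(y\cdot\xi-\psi(y))$. This function is finite and convex. For $\omega$-almost every $y$, the point $\nabla\psi(y)\in B_1$ maximizes $\xi\mapsto y\cdot\xi-V(\xi)$. Define
$$
\Psi(y)=\frac{|y|^2}2+\frac1K\log\int_{B_1}e^{K(y\cdot\xi-V(\xi))}\,d\xi+\text{const},\qquad\Psi(0)=0.
$$
Let $q_y$ be the log-concave probability density proportional to $1_{B_1}e^{K(y\cdot\xi-V(\xi))}$. Denote its mean by $\bar\xi(y)$ and its covariance by $\Sigma(y)$. Then
$$
\nabla\Psi(y)=y+\bar\xi(y),\qquad H(y):=\nabla^2\Psi(y)=I+K\Sigma(y).
$$
Since $|\bar\xi|\le1$ and $0<\Sigma\le I$, assertion 1 follows.

For a small absolute constant $\theta\le1/4$, put
$$
F(y)=\{y+v:\ v\cdot H(y)v<\theta^2/K\}.
$$
Fix $y$ and use the coordinates $\zeta=\Sigma(y)^{-1/2}(\xi-\bar\xi(y))$. In them $q_y$ becomes a density $h$ as in (Q2). If $y+v\in2F(y)$, then $q_{y+v}$ becomes a multiple of $h(\zeta)e^{a\cdot\zeta}$, where
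$$
a=K\Sigma(y)^{1/2}v,\qquad|a|\le2\theta.
$$
We draw two consequences.

First, if $2\theta\le c_1/2$, then (Q2) shows that the moments of order at most two of $he^{a\cdot\zeta}$ differ from those of $h$ by $O(|a|)$. For small $\theta$ this gives
$$
\tfrac12H(y)\le H(y')\le2H(y)\qquad\text{for }y'\in2F(y). \tag{5}
$$

Second, $h$ has mass at least $1/2$ in $\{|\zeta|\le3\}$, so $\sup he^{a\cdot\zeta}\ge c$. Also $he^{a\cdot\zeta}\le C_1e^{-c_1|\zeta|/2}$. Every maximizer therefore satisfies $|\zeta|\le C$. Since $\nabla\psi(y')$ maximizes $q_{y'}$, the map $\nabla\psi$ sends $\omega$-almost all of $F(y)$ into $\bar\xi(y)+C\Sigma(y)^{1/2}B_1$. By (Q1),
$$
\omega(F(y))\le C\sqrt{\det\Sigma(y)}\le CK^{-2}\sqrt{\det H(y)}\le C|F(y)|\det H(y). \tag{6}
$$

Choose a maximal family of points $y_i\in B_1$ for which the sets $\frac14F(y_i)$ are disjoint. It is finite because $H\le2KI$. Put $F_i=F(y_i)$ and $H_i=H(y_i)$.

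For $y\in B_1$, the set $\frac14F(y)$ meets some $\frac14F_i$. Applying (5) at a common point gives $H_i\le4H(y)$, and hence $y\in\frac34F_i$. So the $F_i$ cover $B_1$.

If $y\in2F_i$, then (5) shows that $\frac14F_i\subset4F(y)$ and $|F_i|\ge c|F(y)|$. Disjointness now bounds the overlap. The rest of assertion 2 follows from $H\ge I$. Assertions 3 and 4 are (5) and (6). ∎

## 4. Compensated integrability with a viscous source

Write $z=(t,x)\in\mathbb R^4$, with indices $0,\dots,3$. Let $e_0$ be the time direction and $\Pi=\operatorname{diag}(0,1,1,1)$. We write $A:N=\operatorname{tr}(AN)$.

**Proposition 4.** *Let $A$ be a smooth symmetric matrix field and $g$ a smooth function on $B_2$, with*
$$
\sum_{i,j=0}^3\partial_i\partial_jA_{ij}=\Delta_xg,\qquad A\ge I,\qquad A\ge A_{00}\Pi,\qquad\int_{B_2}(\operatorname{tr}A+g^2)\le M. \tag{7}
$$
*Let $0<r\le1\le R$. Let $f:B_1\to[0,R]$ be measurable, with $f(z)^3\le\det A(z')$ whenever $|z-z'|\le r$. Then for every $\varepsilon>0$,*
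$$
\int_{B_1}f\le C(M,\varepsilon)(R/r)^\varepsilon.
$$

Extend $f$ by zero, let $\omega=f\,dz$, and fix $K\ge2$. For an ellipsoid with $2\mathcal E\subset B_2$, define
$$
W(\mathcal E)=\frac{\big(\int_{2\mathcal E}A:N\big)^{4/3}}{(|\mathcal E|\det N)^{1/3}}+\int_{2\mathcal E}(\operatorname{tr}A+K^4g^2).
$$
Here $N$ is any matrix adapted to $\mathcal E$. The expression is unchanged when $N$ is multiplied by a positive number, so $W$ is well defined.

**Lemma 5.** *There is an absolute constant $C_*\ge2$ with the following property. If $2\mathcal E\subset B_2$ and $\omega(\mathcal E)>0$, then there is an ellipsoid $\mathcal E'$ with $\omega(\mathcal E')>0$ and*
$$
2\mathcal E'\subset2\mathcal E,\qquad|\mathcal E'|\le\frac{|\mathcal E|}K,\qquad\frac{W(\mathcal E')}{\omega(\mathcal E')}\le C_*\frac{W(\mathcal E)}{\omega(\mathcal E)}.
$$

*Proof.* Put $w=W(\mathcal E)$, and normalize the adapted matrix by $|\mathcal E|\det N=w$. The definition of $W$ gives
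$$
\int_{2\mathcal E}A:N\le w,\qquad\int_{2\mathcal E}(\operatorname{tr}A+K^4g^2)\le w. \tag{8}
$$
Write $\mathcal E=\{|N^{1/2}(z-z_0)|<d\}$ and $\Lambda=\Pi:N$.

We shall cover $\mathcal E$ by finitely many ellipsoids $\mathcal E_i$, with adapted matrices $N_i$, such that:

* **(a)** $2\mathcal E_i\subset2\mathcal E$, $\sum_i1_{2\mathcal E_i}\le C$ and $|\mathcal E_i|\le|\mathcal E|/K$;
* **(b)** $\sum_i\int_{2\mathcal E_i}A:N_i\le Cw$;
* **(c)** $|\mathcal E_i|\det N_i\ge cw\pi_i$, where $\pi_i=\omega(\mathcal E_i\cap\mathcal E)/\omega(\mathcal E)$.

This suffices. Since $\sum\pi_i\ge1$, properties (a), (b) and (8) give an index $i$ with
$$
0<\int_{2\mathcal E_i}(A:N_i+\operatorname{tr}A+K^4g^2)\le Cw\pi_i.
$$
By (c),
$$
W(\mathcal E_i)\le(Cw\pi_i)^{4/3}(cw\pi_i)^{-1/3}+Cw\pi_i\le C_*w\pi_i,
$$
and we take $\mathcal E'=\mathcal E_i$. The construction of the cover has two cases.

**Case 1: $\Lambda^2\le K^2\det N$.** The map $z=z_0+dN^{-1/2}y$ sends $B_1$ onto $\mathcal E$. Apply Lemma 3 to the pullback of $\omega|_{\mathcal E}/\omega(\mathcal E)$. Let $\mathcal E_i$ be the image of $F_i$, and put $N_i=N^{1/2}H_iN^{1/2}$. This matrix is adapted to $\mathcal E_i$. Assertion 2 gives (a). Assertion 4 gives (c), because
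$$
|\mathcal E_i|\det N_i=w\,|F_i|\det H_i/|B_1|.
$$

Fix $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_{3/2}$. Set $\Phi(z)=d^2(\chi\Psi)(y)$, so that
$$
\nabla_z^2\Phi=N^{1/2}\,\nabla_y^2(\chi\Psi)\,N^{1/2}.
$$
By assertions 1–3, on $2\mathcal E$ we have
$$
\nabla^2\Phi\ge c\sum_i1_{2\mathcal E_i}N_i-CN,\qquad|\Delta_x\Phi|=|\Pi:\nabla^2\Phi|\le CK\Lambda.
$$
The equation in (7) gives $\int A:\nabla^2\Phi=\int g\,\Delta_x\Phi$. Since $A\ge0$, (8) and Cauchy–Schwarz yield
$$
\sum_i\int_{2\mathcal E_i}A:N_i\le Cw+CK\Lambda\,|\mathcal E|^{1/2}\,K^{-2}w^{1/2}.
$$
In this case $\Lambda|\mathcal E|^{1/2}\le Kw^{1/2}$, so (b) follows.

**Case 2: $\Lambda^2>K^2\det N$.** Put
$$
N'=N+I+\Lambda\,e_0\otimes e_0.
$$
The hypothesis $A\ge A_{00}\Pi$ implies $A_{00}\Lambda\le A:N$. Hence
$$
A:N'\le2A:N+\operatorname{tr}A. \tag{9}
$$
Let $N_x$ be the spatial $3\times3$ block of $N$, whose trace is $\Lambda$. Then
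$$
\det N'=\det(N+I)+\Lambda\det(N_x+I_3)\ge\Lambda^2.
$$
Thus $L:=(\det N'/\det N)^{1/2}>K$.

Choose a maximal $d/2$-separated set of points $z_i\in\mathcal E$ for the norm $|N'^{1/2}\cdot|$. Let $\mathcal E_i$ be the ball of radius $d/2$ about $z_i$ in this norm, and let $N_i=N'$. These balls cover $\mathcal E$, and their doubles have bounded overlap. Since $N'\ge N$, the doubles lie in $2\mathcal E$. Moreover,
$$
|\mathcal E_i|=\frac{|\mathcal E|}{16L},\qquad|\mathcal E_i|\det N'=\frac{Lw}{16}\ge\frac{w\pi_i}{16}.
$$
This proves (a) and (c). Property (b) follows from (8), (9) and the bounded overlap. ∎

*Proof of Proposition 4.* Assume $\omega(B_1)>0$. Starting from $\mathcal E_0=B_1$, Lemma 5 produces ellipsoids $\mathcal E_n$ with
$$
|\mathcal E_n|\le K^{-n}|B_1|,\qquad\frac{W(\mathcal E_n)}{\omega(\mathcal E_n)}\le C_*^n\frac{W(B_1)}{\omega(B_1)}. \tag{10}
$$
Let $n$ be the least integer with $2R^{3/2}K^{-n/4}\le r$. We claim that $W(\mathcal E_n)>\omega(\mathcal E_n)$.

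Suppose not. Take $N$ adapted to $\mathcal E_n$ with $\det N=1$. Then
$$
\Big(\frac1{|\mathcal E_n|}\int_{\mathcal E_n}A:N\Big)^{4/3}\le\frac{W(\mathcal E_n)}{|\mathcal E_n|}\le\sup_{\mathcal E_n}f\le R. \tag{11}
$$
Since $A\ge I$, all eigenvalues of $N$ are at most $R$. Their product is one, so all are at least $R^{-3}$. Consequently
$$
\operatorname{diam}\mathcal E_n\le2R^{3/2}(|\mathcal E_n|/|B_1|)^{1/4}\le r.
$$
The arithmetic–geometric mean inequality and the hypothesis on $f$ now give, everywhere on $\mathcal E_n$,
$$
A:N\ge4(\det A)^{1/4}\ge4\big(\sup_{\mathcal E_n}f\big)^{3/4}.
$$
This contradicts (11) and proves the claim.

By (10),
$$
\omega(B_1)\le C_*^nW(B_1)\le C(M,K)\,(R^6r^{-4})^{\log C_*/\log K}.
$$
Choose $K$ so large that $6\log C_*/\log K\le\varepsilon$. ∎

## 5. Estimates for the density

*Proof of Theorem 2.* Consider the mass–momentum tensor
$$
\mathcal T=\rho\,(1,u)\otimes(1,u)+P\,\Pi.
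$$
Add the time derivative of the continuity equation to the divergence of the momentum equation. This gives the effective flux identity
$$
\sum_{i,j}\partial_i\partial_j\mathcal T_{ij}=\Delta_x(\nu\operatorname{div}u).
$$

It suffices to treat a space-time ball $B(z_0,d)$ whose triple is compactly contained in $(0,T)\times\Omega$, and $r<d/4$. Let $j_r\geq0$ be a space-time mollifier supported in $B_{4r}$, with $j_r\ge cr^{-4}$ on $B_{3r}$. Set
$$
A=I+\Pi+\mathcal T*j_r,\qquad g=\nu\operatorname{div}u*j_r.
$$
Since $\rho\le1+P$, we have
$$
A\ge(2+P*j_r)\Pi\ge(1+\rho*j_r)\Pi=A_{00}\Pi.
$$
Thus (7) holds after dilating $B(z_0,2d)$ to $B_2$, with $M$ independent of $r$.

The matrix $A-(P*j_r)\Pi$ is positive definite. Taking the Schur complement of $A_{00}$ and using Jensen's inequality, we obtain
$$
\det A\ge A_{00}(P*j_r)^3\ge(\rho*j_r)^{1+3\gamma}.
$$
If $|z-z'|\le r$, then $(\rho*j_r)(z')\ge c\rho^r(z)$. Also $\rho^r\le Cr^{-3}$. Proposition 4 therefore applies to $f=(c\rho^r)^{\gamma+1/3}$, with $R=Cr^{-3\gamma-1}$. Renaming $\varepsilon$ finishes the proof. ∎

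From now on $7/6<\gamma\le3/2$, since larger exponents are covered by the Lions–Feireisl theory. Put $p=\gamma+1/3>3/2$, and fix $\alpha,s,q$ with
$$
1<\alpha<3-\frac3p,\qquad\frac6{\alpha+2}<s<2,\qquad\frac1q=\frac1s-\frac12.
$$
Then $3<q<\infty$. Below, $Q=J\times U$ is a cylinder compactly contained in $(0,T)\times\Omega$, where $U$ is a small ball regarded as a subset of $\mathbb R^3$.

**Corollary 6.** *Under the hypotheses of Theorem 2, the function*
$$
\mathfrak m(t)=\sup_{x\in\mathbb R^3,\ 0<\ell\le1}\ell^{-\alpha}\int_{U\cap B(x,\ell)}\rho(t)
$$
*is bounded in $L^p(J)$ by a constant depending only on $E$, $Q$ and the fixed parameters.*

*Proof.* By the mass bound, it suffices to consider small dyadic $\ell$ and balls meeting $U$. Test the continuity equation with a cutoff and use $\rho u\in L^\infty L^1$. This gives
$$
\int_{B(x,\ell)}\rho(t)\le\int_{B(x,2\ell)}\rho(t')+C\frac{|t-t'|}\ell.
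$$
Average over $|t-t'|<r:=\ell^4$. For a slightly larger ball $U'$,
$$
\int_{B(x,\ell)}\rho(t)\le\int_{B(x,3\ell)}\rho^r(t)+C\ell^3\le C\ell^{3-3/p}\big(\|\rho^r(t)\|_{L^p(U')}+1\big).
$$
By Theorem 2, scale $\ell$ contributes at most $C\ell^{3-3/p-\alpha-4\varepsilon/p}$ to $\|\mathfrak m\|_{L^p(J)}$. For small $\varepsilon$ this is summable over dyadic $\ell$. ∎

Let $\eta_\ell$ be an even spatial mollifier supported in $B(0,\ell)$. Put $\kappa=(\alpha+2-6/s)/2>0$.

**Lemma 7.** *Let $\varrho=\rho(t)1_U$. For $w\in W^{1,s}(\mathbb R^3)$ and $\ell\le1$,*
$$
\|w-w*\eta_\ell\|_{L^2(\varrho\,dx)}\le C\mathfrak m(t)^{1/2}\ell^\kappa\|\nabla w\|_{L^s},\qquad
\|w\|_{L^2(\varrho\,dx)}\le C\mathfrak m(t)^{1/2}\|w\|_{W^{1,s}}.
$$

*Proof.* Tile $\mathbb R^3$ by cubes $D$ of side $\ell$. On $D$, Poincaré's inequality gives
$$
|w*\eta_\ell-w*\eta_{\ell/2}|\le C\ell^{1-3/s}\|\nabla w\|_{L^s(3D)}.
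$$
Each cube has $\varrho$-mass at most $C\mathfrak m\ell^\alpha$. Since $s\le2$,
$$
\int\varrho\,|w*\eta_\ell-w*\eta_{\ell/2}|^2\le C\mathfrak m\ell^{2\kappa}\sum_D\|\nabla w\|_{L^s(3D)}^2\le C\mathfrak m\ell^{2\kappa}\|\nabla w\|_{L^s}^2.
$$
Summing over the scales $2^{-j}\ell$ proves the first inequality. For the second, use also $|w*\eta_1|\le C\|w\|_{L^s(3D)}$ on unit cubes. ∎

## 6. Proof of Theorem 1

We follow the Lions–Feireisl scheme, with Lemma 7 replacing the condition $\gamma>3/2$.

### 6.1. Approximation

Let $\delta_n\to0$ and set
$$
\rho_{0,n}=\min(\rho_0,\delta_n^{-1/10}),\qquad m_{0,n}=m_0\,\rho_{0,n}/\rho_0,
$$
with $m_{0,n}=0$ on the vacuum set. Let $(\rho_n,u_n)$ be the solution on $(0,n)$ given by (Q5), with pressure $P_n=\rho_n^\gamma+\delta_n\rho_n^5$. Its initial energy is at most $E_0+o(1)$. Put $m_n=\rho_nu_n$.

Fix $T$; a diagonal argument handles all $T$. The energy inequality bounds $u_n$ in $L^2H^1$. On the torus, the mean of $u_n$ is controlled because the mass and the $L^\gamma$ bound force $\rho_n\ge c$ on a set of measure at least $c$. The energy bounds and the equations give, along a subsequence,
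$$
\rho_n\to\rho\ \text{in }C_wL^\gamma,\qquad m_n\to m\ \text{in }C_wL^{2\gamma/(\gamma+1)},\qquad u_n\rightharpoonup u\ \text{in }L^2H^1.
$$
The limits take the data $(\rho_0,m_0)$. Corollary 6 applies uniformly in $n$. Bars will denote weak limits along further subsequences.

### 6.2. The convective term

Let $X=L^2(J;W^{1,s}(\mathbb R^3))$. Cauchy–Schwarz, the energy bound, Corollary 6 and Lemma 7 give
$$
\iint_Q(\rho_n+|m_n|)|w|\le C\|w\|_X,\qquad
\iint_Q(\rho_n+|m_n|)|w-w*\eta_\ell|\le C\ell^\kappa\|w\|_X. \tag{12}
$$
By weak lower semicontinuity and monotone convergence, (12) also holds for $(\rho,m)$.

Suppose $w_n\rightharpoonup w$ in $X$, with supports in a fixed compact subset of $Q$. Then
$$
\iint\rho_nw_n\to\iint\rho w,\qquad\iint m_nw_n\to\iint mw. \tag{13}
$$
Indeed, by (12), mollifying $w_n$ and $w$ changes these integrals by $O(\ell^\kappa)$, uniformly in $n$. For fixed $\ell$, move the mollifier onto $1_U\rho_n$ or $1_Um_n$. The resulting functions converge boundedly and pointwise, hence strongly in every finite Lebesgue norm on $Q$. This proves (13).

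Take $w_n=\varphi u_n$ with $\varphi\in C_c^\infty(Q)$. We find that $m=\rho u$, and that $\rho_nu_n\otimes u_n\to\rho u\otimes u$ in distributions.

### 6.3. The Newtonian test function

In this subsection $(\rho,u,P)$ denotes any solution of (1) on $Q$ with $P\in L^1(Q)$ that satisfies the above energy bounds and (12). Let $\sigma$ be bounded, with spatial support in a fixed compact subset of $U$, and suppose
$$
\partial_t\sigma+\operatorname{div}(\sigma u)=S\in L^2(J;L^s).
$$
For $\varphi\in C_c^\infty(Q)$ put
$$
v=\nabla\Delta^{-1}\sigma,\qquad Z=(\partial_t+u\cdot\nabla)(\varphi v),\qquad G=P-\nu\operatorname{div}u.
$$
Extend $u|_U$ to an element of $L^2(J;H^1(\mathbb R^3))$. We have the commutator formula
$$
(\partial_t+u\cdot\nabla)v=\nabla\Delta^{-1}S+\sum_j[u_j,\partial_j\nabla\Delta^{-1}]\sigma.
$$
By (Q3), the Calderón–Zygmund inequality and $q>3$,
$$
\|v\|_{L^\infty(Q)}+\|Z\|_X\le C_\varphi\big(\|\sigma\|_{L^\infty L^q}+\|S\|_{L^2L^s}\big). \tag{14}
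$$
Testing the momentum equation with $\varphi v$ gives
$$
\iint\varphi\,G\sigma=-\iint G\,\nabla\varphi\cdot v+\mu\iint\operatorname{curl}u\cdot(\nabla\varphi\times v)-\iint\rho u\cdot Z. \tag{15}
$$

To justify (15), first replace $\sigma$ by $\sigma*\eta_\ell$. The test function then has a bounded spatial gradient and a time derivative in $L^2L^\infty$, so it is admissible. By (Q4), the corresponding source tends to $S$ in $L^2L^s$. By (Q3) and dominated convergence in time, the corresponding $Z$ converges in $X$. The last term of (15) therefore converges by (12). The other terms converge by dominated convergence.

### 6.4. Pressure and effective flux

Let $T_k(z)=kT_1(z/k)$. Here $T_1$ is smooth, concave and nondecreasing, with $T_1(z)=z$ for $z\le1$ and $T_1(z)=2$ for $z\ge3$. Take $\varphi\ge0$, and let $\zeta\in C_c^\infty(U)$ equal one on the spatial support of $\varphi$. By (3), $\sigma_n=\zeta b(\rho_n)$ has source
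$$
S_n=b(\rho_n)\,u_n\cdot\nabla\zeta-\zeta\,(\rho_nb'(\rho_n)-b(\rho_n))\operatorname{div}u_n.
$$

First choose $b=(1+T_k)^\vartheta$ with $\vartheta=\gamma/q$. Since $0\le zb'(z)\le b(z)\le(1+z)^\vartheta$, the right side of (14) is bounded uniformly in $n$ and $k$. Use (12) in (15) and let $k\to\infty$. This gives
$$
\iint\varphi\,P_n(1+\rho_n)^\vartheta\le C_\varphi.
$$
Hence $\delta_n\rho_n^5\to0$ in $L^1_{\rm loc}$, and $\rho_n^\gamma\rightharpoonup\overline P$ weakly in $L^1_{\rm loc}$. By Section 6.2, $(\rho,u,\overline P)$ solves (1).

Next choose $b=T_k$ with $k$ fixed. By (3), $T_k(\rho_n)\to\overline{T_k}$ in $C_wL^q$. It follows that $v_n\to v$ locally uniformly, and that $\sigma_n$ and $\nabla v_n$ converge strongly in $L^2H^{-1}_{\rm loc}$. Their products with $u_n$ therefore pass to the limit.

So $\sigma=\zeta\overline{T_k}$ satisfies the hypotheses of Section 6.3 for the limit solution, and (14) shows that $Z_n\rightharpoonup Z$ in $X$. By (13), the right side of (15) for the approximations converges to the right side of (15) for the limit. Comparing the left sides gives, almost everywhere,
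$$
\overline{\rho^\gamma T_k}-\overline P\;\overline{T_k}
=\nu\big(\overline{T_k\operatorname{div}u}-\overline{T_k}\operatorname{div}u\big). \tag{16}
$$

### 6.5. Strong convergence of the density

The remaining argument is that of [6]. We include it to show that it needs only $\gamma>1$.

**Oscillations.** For $a,a'\ge0$,
$$
(a^\gamma-a'^\gamma)(T_k(a)-T_k(a'))\ge|T_k(a)-T_k(a')|^{\gamma+1}.
$$
Convexity gives $\overline P\ge\rho^\gamma$, and concavity gives $\overline{T_k}\le T_k(\rho)$. Hence the left side of (16) dominates the weak limit of $|T_k(\rho_n)-T_k(\rho)|^{\gamma+1}$. In particular, both sides of (16) are nonnegative. Integrating over $(0,T)\times\Omega$,
$$
\limsup_n\|T_k(\rho_n)-T_k(\rho)\|_{L^{\gamma+1}}^{\gamma+1}\le C\limsup_n\|T_k(\rho_n)-T_k(\rho)\|_{L^2}.
$$
Since $\gamma+1>2$, we conclude that
$$
\sup_k\limsup_n\|T_k(\rho_n)-T_k(\rho)\|_{L^{\gamma+1}}\le C. \tag{17}
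$$
Both $T_k(\rho)$ and $\overline{T_k}$ lie within $Ck^{1-\gamma}$ of $\rho$ in $L^1$. Interpolation with (17) gives
$$
\|T_k(\rho)-\overline{T_k}\|_{L^2}\to0\qquad(k\to\infty). \tag{18}
$$

**Renormalization.** Extend $(\rho_n,u_n)$ to $-1<t<0$ by $(\rho_{0,n},0)$. By (Q4), equation (3) still holds, and it now encodes the initial data. Put $Y_n=T_k(\rho_n)-\rho_nT_k'(\rho_n)$. In the limit,
$$
\partial_t\overline{T_k}+\operatorname{div}(\overline{T_k}\,u)=\overline{Y\operatorname{div}u}.
$$
Let $b'=0$ on $[a,\infty)$. By (Q4), $\overline{T_k}$ satisfies (3) with right side $b'(\overline{T_k})\,\overline{Y\operatorname{div}u}$.

We have $0\le Y_n\le T_k(\rho_n)1_{\{\rho_n>k\}}$, so $\|Y_n\|_{L^1}\le Ck^{1-\gamma}$. On the set $\{\overline{T_k}\le a\}$, (17) bounds $\limsup_n\|Y_n\|_{L^{\gamma+1}}$ independently of $k$. By interpolation, $\limsup_n\|Y_n\|_{L^2}$ on this set tends to zero as $k\to\infty$. The right side therefore tends to zero in $L^1$. Thus $(\rho,u)$ satisfies (3), with initial value $\rho_0$.

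**Conclusion.** Let
$$
L_k(z)=z\int_1^z\frac{T_k(y)}{y^2}\,dy,\qquad\text{so that}\qquad zL_k'-L_k=T_k.
$$
This function is affine for large $z$. It is admissible in (3), as one sees by using $L_k(z+\epsilon)$ and letting $\epsilon\to0$. Integrate (3) in space for $\rho_n$ and for $\rho$, and subtract. The sign in (16) gives, for almost every $t$,
$$
\limsup_n\int_\Omega\big(L_k(\rho_n)-L_k(\rho)\big)(t)\le\int_0^t\!\!\int_\Omega\big(T_k(\rho)-\overline{T_k}\big)\operatorname{div}u.
$$
The right side tends to zero by (18). For $k\ge1$ we also have $|L_k(z)-z\log z|\le z\log z\,1_{\{z>k\}}$, and the $L^\gamma$ bound makes the integral of this error uniformly small. Hence
$$
\limsup_n\int_\Omega\rho_n\log\rho_n\,(t)\le\int_\Omega\rho\log\rho\,(t).
$$
Weak convergence and the strict convexity of $z\log z$ imply $\rho_n(t)\to\rho(t)$ in $L^1$. Therefore $\overline P=\rho^\gamma$.

Finally, (4) follows from the approximate energy inequalities by weak lower semicontinuity, since $(\rho,m)\mapsto|m|^2/\rho$ is convex. This proves Theorem 1. ∎
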